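\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\bE}{\mathbf E}
\newcommand{\bI}{\mathbf I}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bM}{\mathbf M}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title[Vortices and constant scalar curvature]{Moduli of Vortices and K\"ahler Metrics of Constant Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli space of $d\ge2$ local ${\rm U}(r)$ vortices on a compact Riemann surface is a Quot scheme. For surfaces of positive genus and large area, we determine when the K\"ahler class of its $L^2$ metric contains a metric of constant scalar curvature. Such a metric exists if $4^{r-1}/\binom{2r}{r}<1+1/d$, and the class is K-unstable if the opposite strict inequality holds. This decides every pair $(r,d)$ except $(5,63)$. In particular, every symmetric product of a compact Riemann surface carries a K\"ahler metric of constant scalar curvature; in this abelian case our bound on the area is explicit.
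\end{abstract}

\maketitle

\section{Introduction}

Vortices are the energy minimizers of Yang--Mills--Higgs theories on a surface at critical coupling, and their moduli spaces form a natural family of compact K\"ahler manifolds. Let $\Sigma$ be a compact connected Riemann surface of genus $g$ with a K\"ahler metric, and let $W\to\Sigma$ be a Hermitian vector bundle of rank $r$ and degree $d$. A local vortex consists of a unitary connection $A$ on $W$ and a section $\Phi$ of $W^{\oplus r}$ such that
\[
\bar\partial_A\Phi=0,\qquad \sqrt{-1}*F_A+\tfrac12(\Phi\Phi^\dagger-\tau\,{\rm Id})=0,
\]
where $\tau>0$ is fixed. When the area of $\Sigma$ is large enough, the space of solutions modulo gauge is the Quot scheme
\[
Q=Q(r,d)
\]
of torsion quotients of $\mathcal O_\Sigma^{\oplus r}$ of length $d$. It is a projective manifold of dimension $rd$; see \cite{BDW,BGL,BiR}. For $r=1$ it is the symmetric product $\Sym^d\Sigma$ \cite{Br}. Up to a positive factor, the $L^2$ metric on $Q$ has K\"ahler class
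\begin{equation}\label{class}
h+a\eta ,
\end{equation}
where $h$ and $\eta$ are tautological classes, recalled in Section~\ref{quot}, and $a$ is an increasing affine function of the area \cite{MN,Ba}.

Earlier work on the curvature of these spaces has mostly concerned obstructions. B\"okstedt and Rom\~ao \cite{BoR} ruled out nonnegative bisectional curvature on a range of symmetric products, and Biswas and Seshadri \cite{BS} treated Quot schemes. Here we consider Calabi's existence problem: does the class \eqref{class} contain a K\"ahler metric of constant scalar curvature (a cscK metric)?

General theorems give partial information when $r=1$. In genus zero or one, the symmetric products have locally symmetric metrics. For $d\le g-1$, there are cscK metrics in classes close to the canonical class, by the Aubin--Yau theorem and by \cite{JSS}. For $d=g=2$ one can use the blow-up theorem of \cite{AP}. For $d\ge2g-1$, the symmetric product is the projectivization of a stable bundle on the Jacobian \cite{EL}, which is the setting of Hong's construction \cite{Ho}. The last two methods concern areas close to the smallest admissible one. When $g<d<2g-1$, we know of no earlier existence result in any K\"ahler class, and the same is true when $r,d\ge2$ and $g\ge1$. In the latter case $Q$ is a Fano fibration over $\Sym^d\Sigma$, but it has singular fibres, so the adiabatic constructions for submersions in \cite{Ho,F,DS} do not apply.

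In this paper, we answer the question for $g\ge1$, $d\ge2$ and large area, with one exception. The answer depends on the number
\[
w_r=4^{r-1}\Big/\binom{2r}{r}.
\]
We prove in Theorems~\ref{abelian} and~\ref{main} that, for all large $a$, \emph{the class \eqref{class} contains a cscK metric if $w_r<1+1/d$, and is K-unstable if $w_r>1+1/d$}. The sequence $w_r$ is increasing and begins with $\frac12,\frac23,\frac45,\frac{32}{35},\frac{64}{63}$, which gives the following table.
\[
\begin{array}{c|c|c|c|c|c|c|c}
r&\le4&5&6&7&8&9,10,11&\ge12\\ \hline
\text{cscK}&\text{all }d&d\le62&d\le9&d\le5&d\le3&d=2&\text{none}\\
\text{unstable}&\text{none}&d\ge64&d\ge10&d\ge6&d\ge4&d\ge3&\text{all }d
\end{array}
\]
Equality occurs only for $(r,d)=(5,63)$, which we do not decide. No genericity assumption on $\Sigma$ is needed.

The threshold comes from collisions of vortices. At large area, the singular fibres of $Q\to\Sym^d\Sigma$ act on the base as a boundary divisor along the discriminant, with coefficient $w_r-\frac12$. The log canonical threshold of the discriminant is $\frac12+\frac1d$, and the answer changes when the first number passes the second. We compute the coefficient in Section~\ref{quot}. In Section~\ref{sym} we show that the base has coercive K-energy whenever the coefficient is below the threshold. The main point there is that $(\Sym^d\Sigma,\eta)$ has the same stability threshold as $(\PP^d,\mathcal O(1))$. In Section~\ref{nonab} we pass from the base to $Q$.

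\section{Energy functionals and existence criteria}\label{prelim}

We collect here the results from K\"ahler geometry that will be used. We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\Ric\Omega=-dd^c\log\Omega$ for a volume form $\Omega$.

Let $Y$ be a compact K\"ahler manifold of dimension $n$, and let $\omega\ge0$ be a closed $(1,1)$-form with $V=\int\omega^n>0$. Put $\omega_\varphi=\omega+dd^c\varphi$ and $\MA(\varphi)=\omega_\varphi^n/V$. For a closed real $(1,1)$-form $\chi$, the functionals $\bE$ and $\bJ_\chi$ vanish at $0$ and have differentials
\begin{equation}\label{var}
\MA(\varphi)\qquad\text{and}\qquad \frac1V\big(n\chi\wedge\omega_\varphi^{n-1}-c_\chi\omega_\varphi^n\big)
\end{equation}
respectively, where $c_\chi=\frac nV\int\chi\wedge\omega^{n-1}$. Both extend to continuous $\omega$-psh functions and are continuous under uniform limits. On such functions $\bE$ is increasing and concave. The functional $\bJ_\chi$ is linear in $\chi$, and
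\begin{equation}\label{ident}
\bJ_\omega(\varphi)=\bE(\varphi)-\int\varphi\MA(\varphi),\qquad
\bJ_{dd^cf}(\varphi)=\int f\,(\MA(\varphi)-\MA(0)).
\end{equation}
Hence $\bJ_\chi$ depends only on $[\chi]$, up to a bounded term.

The entropy of a probability measure $\mu$ is $\Ent(\mu|\Omega)=\int\log(\mu/\Omega)\,d\mu$. Jensen's inequality gives
\begin{equation}\label{jensen}
\Ent(\mu|\Omega)\ge\int f\,d\mu-\log\int e^f\Omega .
\end{equation}

Suppose from now on that $\omega$ is K\"ahler. Up to a constant, the K-energy is \cite{Ch2}
\[
\bM(\varphi)=\Ent(\MA(\varphi)|\Omega)+\bJ_{-\Ric\Omega}(\varphi).
\]
The three nonnegative quantities
\[
\bJ_\omega(\varphi),\qquad \sup\varphi-\bE(\varphi),\qquad \sup\varphi-\int\varphi\MA(\varphi)
\]
bound one another up to multiplicative and additive constants. A functional is \emph{coercive} if it is at least $\varepsilon\bJ_\omega-C$ for some $\varepsilon>0$. The entropy of $\MA(\varphi)$ is coercive, by \eqref{jensen} and the positivity of Tian's $\alpha$-invariant.

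Two smooth K\"ahler potentials are joined by a $C^1$ weak geodesic $\varphi_t$, which is convex in $t$. Along it $\bE$ is affine, and $\bJ_\chi$ is convex if $\chi\ge0$. The restriction of $\varphi_t$ to a compact complex submanifold is a subgeodesic, along which the functional $\bE$ of the submanifold is convex. Derivatives at $t=0$ are computed by \eqref{var}. For these facts see \cite{Ch1,Ch2,BB}. They imply that
\begin{equation}\label{Jpos}
\bJ_\chi\ge0\quad\text{if $\chi\ge0$ and ${\rm tr}_\omega\chi$ is constant.}
\end{equation}

\begin{theorem}[Chen--Cheng {\cite[Theorem 4.1]{CC}}]\label{CC}
Let $G$ be a compact group of automorphisms preserving $\omega$. If $\bM$ is coercive on smooth $G$-invariant K\"ahler potentials, then $[\omega]$ contains a cscK metric.
\end{theorem}

The group is not mentioned in the cited statement. However, the proof uses coercivity only at the critical points of $t\bM+(1-t)\bJ_\omega$ with $t<1$. These are unique up to constants, hence $G$-invariant.

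For an ample $\mathbb R$-divisor $L$, the stability threshold is $\delta(L)=\inf_E A_Y(E)/S_L(E)$. Here $E$ runs over prime divisors over $Y$, $A_Y$ is the log discrepancy, and $S_L(E)=(L^n)^{-1}\int_0^\infty{\rm vol}(L-xE)\,dx$. The function $\delta$ is continuous \cite{Z1}.

\begin{theorem}[Zhang {\cite[Theorem 2.2]{Z2}}]\label{Zh}
If $\omega\in c_1(L)$ and $0<\lambda<\delta(L)$, then $\int e^{-\lambda(\varphi-\bE(\varphi))}\Omega$ is bounded on the space of K\"ahler potentials.
\end{theorem}

By uniform approximation and \eqref{jensen}, it follows that
\begin{equation}\label{entdelta}
\Ent(\MA(\varphi)|\Omega)\ge\lambda\bJ_\omega(\varphi)-C
\end{equation}
for all continuous $\omega$-psh functions $\varphi$.

\begin{theorem}[G. Chen {\cite[Theorem 1.1]{C}}]\label{GC}
Let $\chi$ be a K\"ahler form. Suppose that there is $\varepsilon>0$ such that
\[
\int_Z\big(c_\chi\omega^k-k\chi\wedge\omega^{k-1}\big)\ge\varepsilon(n-k)\int_Z\omega^k
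\]
for every subvariety $Z$ of dimension $0<k<n$. Then $\bJ_\chi$ is bounded below.
\end{theorem}

Finally, put $\bI(u,v)=\int(u-v)(\MA(v)-\MA(u))\ge0$. Let $u_j,v_j$ $(0\le j\le n)$ be bounded $\omega$-psh functions with $\bI(u_j,0),\bI(v_j,0)\le\Lambda$. By \cite[Lemma A.1]{BBJ}, with $\gamma=2^{-n}$,
\begin{multline}\label{holder}
\Big|\int(u_0-v_0)\,(\omega_{u_1}\wedge\dots\wedge\omega_{u_n}-\omega_{v_1}\wedge\dots\wedge\omega_{v_n})\Big|\\
\le C\,\bI(u_0,v_0)^\gamma\max_{j\ge1}\bI(u_j,v_j)^\gamma\Lambda^{1-2\gamma}.
\end{multline}

\section{The Quot scheme as a fibration}\label{quot}

Throughout, $g\ge1$ and $d\ge2$. We put
\[
X=\Sym^d\Sigma,\quad B=\Sigma^d,\quad F=(\PP^{r-1})^d,\quad N=(r-1)d,\quad n=rd,
\]
and $V_F=c_1(F)^N$. Let $q:B\to X$ be the quotient by $\mathfrak S_d$, and let $D=\sum_{i<j}D_{ij}$, where $D_{ij}=\{z_i=z_j\}$. The discriminant $\Delta\subset X$ satisfies $q^*\Delta=2D$, and $K_B=q^*K_X+D$. The class $\eta$ is that of the ample divisor $z+\Sym^{d-1}\Sigma\subset X$. We omit pull-backs from the notation when no confusion can arise.

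Let $\pi:Q\to X$ send a quotient to its support, counted with multiplicity. Let $\mathcal T$ be the universal quotient on $Q\times\Sigma$, and let $h$ be the first Chern class of its direct image on $Q$. Twisting by a line bundle on $\Sigma$ of large degree $a$ gives Grothendieck's embedding of $Q$ in a Grassmannian, described for vortices in \cite{BiR}. Its Pl\"ucker class is $h+a\eta$, which is therefore ample.

By \cite[Proposition 3.1]{Ba}, the $L^2$ class is a positive combination of $\tau{\rm Vol}(\Sigma)\,\eta$ and $-\int_\Sigma{\rm ch}_2(\mathcal W)$. Here the universal bundle $\mathcal W$ is dual to the kernel of $\mathcal O^{\oplus r}\to\mathcal T$. The Grothendieck--Riemann--Roch theorem identifies the second class with $h+(g-1)\eta$, and this gives \eqref{class}.

It is convenient to order the vortices. Let $\tQ$ parametrize chains
\[
\mathcal O_\Sigma^{\oplus r}=S_0\supset S_1\supset\dots\supset S_d,
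\]
with $S_{i-1}/S_i$ of length one and supported at $z_i$. The map $p:\tQ\to B$ is a tower of projective bundles, whose $i$-th step is the bundle of one-dimensional quotients of $R_i=S_{i-1}|_{z_i}$. In particular, $p$ is a submersion. If $y_i$ is the first Chern class of the tautological quotient $\mathcal O_i(1)$, then the forgetful map $f:\tQ\to Q$ satisfies $f^*h=\sum y_i$. Over $B^\circ=B\setminus D$ we have ${\rm U}(r)$-equivariant identifications
\begin{equation}\label{triv}
p^{-1}(B^\circ)=B^\circ\times F,\qquad \pi^{-1}(X\setminus\Delta)=(B^\circ\times F)/\mathfrak S_d .
\end{equation}
In K-theory,
\begin{equation}\label{K}
[R_i]=r-\sum_{j<i}\big([\mathcal O_j(1)]-[\mathcal O_j(1)(-D_{ji})]\big).
\end{equation}

\begin{lemma}\label{canon}
On $\tQ$ we have $c_1(f^*K_{Q/X})=-rh-[D]$, where $K_{Q/X}=K_Q-\pi^*K_X$.
\end{lemma}

\begin{proof}
Let $Q'\subset Q$ be the open set of quotients that are isomorphic to the structure sheaf of a divisor. Locally, such a quotient is specified by the divisor and $r-1$ functions on it, so $Q'\to X$ is smooth. The map $f^{-1}(Q')\to Q'\times_XB$ is a bijective morphism of smooth varieties, hence an isomorphism.

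The complement of $f^{-1}(Q')$ lies in the union of the irreducible divisors $p^{-1}(D_{ij})$ and contains none of them. It thus has codimension at least two, and $f^*K_{Q/X}=K_{\tQ/B}$. By \eqref{K}, the latter has class $\sum_i(c_1(R_i)-ry_i)=-rh-[D]$.
\end{proof}

\begin{lemma}\label{push}
We have $p_*\big((rh)^{N+1}\big)=-2w_r(N+1)V_F\,[D]$.
\end{lemma}

\begin{proof}
We work modulo the ideal generated by products of two classes $[D_{ij}]$. The $i$-th projection sends $\sum_k y_i^{r-1+k}$ to
\[
c(R_i^*)^{-1}=\prod_{j<i}\frac{1-y_j}{1-y_j+[D_{ji}]}\equiv1-\sum_{j<i}\frac{[D_{ji}]}{1-y_j}.
\]
It therefore sends $e^{y_i}$ to
\[
\frac1{(r-1)!}-\sum_{j<i}[D_{ji}]\sum_{k\ge0}\frac{y_j^k}{(r+k)!}.
\]
In a term that already contains a diagonal, the remaining projections may be computed as for trivial bundles. Then $y_j^ke^{y_j}$ is sent to $1/(r-1-k)!$ for $k<r$, and to zero otherwise. Hence $p_*e^h\equiv(r-1)!^{-d}(1-c\,[D])$, where
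\[
c=\sum_{k=0}^{r-1}\frac{(r-1)!^2}{(r+k)!\,(r-1-k)!}=\frac{(r-1)!^2\,4^{r-1}}{(2r-1)!}=\frac{2w_r}{r}.
\]
Comparing the terms of degrees zero and two gives $p_*h^{N+1}=-c\,(N+1)\,p_*(h^N)\,[D]$. Since $p_*((rh)^N)=V_F$, the lemma follows.
\end{proof}

\section{Abelian vortices: $r=1$}\label{sym}

\subsection{Background on symmetric products}

Let $\theta$ be the pull-back to $X$ of the principal polarization of the Jacobian. We have \cite{ACGH}
\begin{equation}\label{classes}
[D]=(d+g-1)\eta-\theta,\qquad c_1(K_X)=\theta-n_0\eta,\qquad n_0:=d+1-g .
\end{equation}
On $X$, the number $\theta^j\eta^{d-j}$ equals $g(g-1)\cdots(g-j+1)$. For $r=1$ we have $h=-[D]$, so \eqref{class} becomes $\theta+s\eta$ with $s=a-d-g+1$.

Let $\zeta_1,\dots,\zeta_g$ be holomorphic $1$-forms on $\Sigma$ with $\sqrt{-1}\int\zeta_k\wedge\bar\zeta_l=\delta_{kl}$. On $B$, the classes $\eta$ and $\theta$ are represented by
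\[
\alpha=\frac{\sqrt{-1}}g\sum_{i,k}\zeta_k(z_i)\wedge\overline{\zeta_k(z_i)},\qquad
\Theta=\sqrt{-1}\sum_{i,j,k}\zeta_k(z_i)\wedge\overline{\zeta_k(z_j)}.
\]
The form $\alpha$ is K\"ahler, because $|K_\Sigma|$ has no base points. Moreover,
\begin{equation}\label{trace}
\Theta\ge0,\qquad {\rm tr}_\alpha\Theta=dg,\qquad\text{and hence}\qquad dg\,\alpha-\Theta\ge0.
\end{equation}

For $t\ge0$ put $L_t=\eta+t\theta$ and $P(t)=L_t^d=\sum a_jt^j$. The coefficients satisfy
\[
(j+1)a_{j+1}=(d-j)(g-j)a_j\ge\big(dg-(d+g-1)j\big)a_j,
\]
so that
\begin{equation}\label{logder}
\frac{P'(t)}{P(t)}\ge\frac{dg}{1+(d+g-1)t}.
\end{equation}

\subsection{Existence of cscK metrics}

Our goal in this subsection is the following result.

\begin{theorem}\label{abelian}
The class $\eta$ on $\Sym^d\Sigma$ contains a cscK metric. So does $\theta+s\eta$, for every real number $s\ge\max\{d(d+1),\,g-1-d\}$.
\end{theorem}

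Since $c_1(X)\eta^{d-1}=d+1-2g$, the metric in $\eta$ has negative, zero or positive scalar curvature according as $d$ is less than, equal to or greater than $2g-1$.

We split the K-energy into a part controlled by $\delta$ and a $\bJ$-functional, a device used in \cite{Z1,Z2}. The threshold is estimated with a flag, in the spirit of \cite{BJ,AZ}.

\begin{lemma}\label{delta}
For $t\ge0$,
\[
\delta(L_t)\ge\frac{d+1}{1+gt+\binom d2gt^2}.
\]
Moreover, $\delta(\eta)=d+1$.
\end{lemma}

\begin{proof}
By continuity we may take $t$ rational. Let $E$ be a prime divisor over $X$, and let $x=x_1+\dots+x_d$ be a point of its centre. Consider the smooth flag
\[
Y_k=x_1+\dots+x_k+\Sym^{d-k}\Sigma .
\]
The divisor $Y_k\subset Y_{k-1}$ has class $\eta$. Let ${\rm val}$ be the $\mathbb Z^d$-valued valuation of this flag. The associated Okounkov body $O$ of $L_t$ has volume $P(t)/d!$ \cite{LM}. Denote its barycentre by $(o_1,\dots,o_d)$.

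For large divisible $m$, choose a basis of $H^0(mL_t)$ compatible with the two filtrations defined by ${\rm ord}_E$ and ${\rm val}$. Let $s_m$ be the product of its $N_m$ elements. By \cite{BJ},
\[
\frac{{\rm ord}_E(s_m)}{mN_m}\longrightarrow S_{L_t}(E),\qquad
\frac{{\rm val}_i(s_m)}{mN_m}\longrightarrow o_i .
\]
In coordinates adapted to the flag, a weighted rescaling degenerates $s_m$ to the monomial with exponent ${\rm val}(s_m)$. Semicontinuity \cite{DK} gives ${\rm lct}_x(s_m)\ge1/\max_i{\rm val}_i(s_m)$. As $A_X(E)\ge{\rm lct}_x(s_m)\,{\rm ord}_E(s_m)$, we obtain
\[
S_{L_t}(E)\le A_X(E)\max_io_i .
\]

On the curve $Y_{d-1}$, the classes $L_t$ and $\eta$ have degrees $T=1+gt$ and $1$. Therefore $O$ lies in the simplex $\{u_i\ge0,\ \sum u_i\le T\}$. Put $v=P(t)^{1/d}$. Among subsets of this simplex of volume $v^d/d!$, the mean of $u_i$ is largest for $\{u_i\ge T-v\}$. Thus $o_i\le T-\frac d{d+1}v$.

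By \eqref{logder},
\[
\Big(\log\frac vT\Big)'\ge-\frac{g(d-1)t}{(1+gt)^2}.
\]
We integrate and use $e^{-y}\ge1-y$ and $(1+y)\log(1+y)-y\le y^2/2$ for $y\ge0$. This gives $v\ge T-g(d-1)t^2/2$. Hence $(d+1)o_i\le1+gt+\binom d2gt^2$, which proves the inequality. For $t=0$ equality holds, since $S_\eta(Y_1)=1/(d+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{abelian}]
We must treat $L=L_t$ when $0\le t\le1/(d(d+1))$ and $1+n_0t\ge0$. In this range,
\[
(d^2+1)t+\tfrac12(d^3-d)t^2\le1-\frac{d-1}{2d(d+1)}<1 .
\]
Lemma~\ref{delta} then gives
\[
\delta(L)-n_0\ge g\big(1-(d+1)t-\tfrac12(d^3-d)t^2\big)>d(d-1)gt .
\]
Choose $0<\lambda<\delta(L)$ with $\varepsilon:=\lambda-n_0-d(d-1)gt>0$. The class
\[
c_1(K_X)+\lambda L=(1+n_0t)\theta+(\lambda-n_0)L
\]
contains a K\"ahler form $\chi$, and $c_\chi=(1+n_0t)P'/P+(\lambda-n_0)d$.

Let $Z\subset X$ be a subvariety of dimension $0<k<d$. The ratio $k\,\theta L^{k-1}Z/(L^kZ)$ is an average over $q^{-1}(Z)$ of the tangential trace of $\Theta$ with respect to $\alpha+t\Theta$. The tangential trace is at most the full trace. By \eqref{trace} and the concavity of $y/(1+ty)$, the full trace is at most $dg/(1+gt)$. Using \eqref{logder} and $0\le1+n_0t\le1+(d+g-1)t$, we find
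\[
(1+n_0t)\Big(\frac{k\,\theta L^{k-1}Z}{L^kZ}-\frac{P'}P\Big)\le d(d-1)gt .
\]
Hence the hypothesis of Theorem~\ref{GC} holds, and $\bJ_\chi$ is bounded below. For a K\"ahler form $\omega$ in the class $L$,
\[
\bM=\big(\Ent-\lambda\bJ_\omega\big)+\bJ_\chi+O(1).
\]
This is coercive, by \eqref{entdelta} applied with a number between $\lambda$ and $\delta(L)$. Theorem~\ref{CC} completes the proof.
\end{proof}

\subsection{A boundary along the diagonal}

Let $\mathcal P$ be the set of continuous $\mathfrak S_d$-invariant $\alpha$-psh functions on $B$. Let $\mathcal P_\infty$ consist of those $u$ for which $\alpha_u$ is the pull-back of a smooth K\"ahler form on $X$. Subtracting a fixed element of $\mathcal P_\infty$ identifies $\mathcal P$ with the continuous psh potentials of a K\"ahler form on $X$. By Richberg's theorem, $\mathcal P_\infty$ is uniformly dense in $\mathcal P$.

Put $\Omega_B=\alpha^d/d!$. Put also $\ell=-\log|s_D|^2\ge0$, where $s_D$ is the canonical section of $\mathcal O(D)$, measured in a smooth Hermitian metric. The function $e^{b\ell}$ is integrable for $b<2/d$, since in local coordinates
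\[
\prod_{i<j}|z_i-z_j|^{-2b}\le\frac1d\sum_i\prod_{j\ne i}|z_i-z_j|^{-bd}.
\]
Given a smooth closed real $(1,1)$-form $\sigma$ representing $K_B+bD$, define
\[
\bM_b(u)=\Ent(\MA(u)|\Omega_B)-b\int\ell\MA(u)+\bJ_\sigma(u).
\]
Up to a bounded term, this is the K-energy of the pair $(X,\frac{1+b}2\Delta)$.

\begin{proposition}\label{base}
If $-1\le b<2/d$, there are $\varepsilon,C>0$ such that
\[
\bM_b(u)\ge\varepsilon\Big(\sup u-\bE(u)+\int\ell\MA(u)\Big)-C
\]
for all $u\in\mathcal P$ whose Monge--Amp\`ere measure has bounded density.
\end{proposition}

\begin{proof}
Write $\nu=\MA(u)$ and $H=\Ent(\nu|\Omega_B)$. By \eqref{jensen},
\begin{equation}\label{ellent}
b'\int\ell\,d\nu\le H+C_{b'}\qquad(0<b'<2/d).
\end{equation}
Since $H$ is coercive, it suffices to prove $\bM_b\ge\varepsilon H-C$.

Suppose first that $0\le b<2/d$. By \eqref{classes}, the class of $K_B+bD$ is
\[
b\,(dg\,\eta-\theta)+(g-1)\big(2-b(d-1)\big)\eta .
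\]
Both coefficients are nonnegative, so $\bJ_\sigma\ge-C$ by \eqref{trace} and \eqref{Jpos}. Taking $b'>b$ in \eqref{ellent} gives $\bM_b\ge(1-b/b')H-C$.

Suppose next that $b=-1$. A volume form on $X$ pulls back to a form comparable to $e^{-\ell}\Omega_B$. Lemma~\ref{delta} and \eqref{entdelta} therefore give
\[
H+\int\ell\,d\nu\ge(d+\tfrac12)\bJ_\alpha(u)-C .
\]
On the other hand, $\bJ_\sigma=\bJ_\Theta-n_0\bJ_\alpha+O(1)\ge-d\,\bJ_\alpha-C$. Hence $\bM_{-1}\ge H/(2d+1)-C$.

For $-1<b<0$, take a convex combination of the cases $b=-1$ and $b=0$.
\end{proof}

\section{Nonabelian vortices: $r\ge2$}\label{nonab}

\subsection{The threshold at large area}\label{setup}

We can now state the main result.

\begin{theorem}\label{main}
Let $\Sigma$ have genus $g\ge1$, and let $r,d\ge2$. For all sufficiently large real $a$, the following hold.
\begin{itemize}
\item[(i)] If $w_r<1+1/d$, the class $h+a\eta$ on $Q(r,d)$ contains a cscK metric.
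\item[(ii)] If $w_r>1+1/d$, this class is K-unstable and contains no cscK metric.
\end{itemize}
\end{theorem}

From now on we put
\[
b=2w_r-2>-1,
\]
so that the two cases are $b<2/d$ and $b>2/d$. To prove (i), we bound the K-energy of $Q$ from below by $\bM_b$. There are error terms, but they are absorbed by two positive terms whose coefficients grow with $a$.

Choose a ${\rm U}(r)$-invariant K\"ahler form $\beta$ on $Q$ in a class $rh+a_0\eta$. By Lemma~\ref{canon}, there are a closed form $\xi$ on $X$ and an invariant volume form $\Omega$ on $Q$ with
\begin{equation}\label{ric}
-\Ric\Omega=\xi-\beta,\qquad q^*[\xi]=c_1(K_B)-2[D]+a_0\eta .
\end{equation}
Adding to $\beta$ and $\xi$ the same large multiple of a K\"ahler form in $\eta$, and changing $a_0$ accordingly, we arrange that
\begin{equation}\label{xibeta}
0\le\xi\le\big(1+\tfrac1{2d}\big)\beta\quad\text{on }Q .
\end{equation}
Define smooth forms on $B$ by
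\[
\beta_1=\frac{p_*\beta^{N+1}}{(N+1)V_F},\qquad \sigma=\xi-\beta_1 .
\]
Lemma~\ref{push} gives $[\beta_1]=a_0\eta-2w_r[D]$, so $\sigma$ represents $K_B+bD$. We use this form in the definition of $\bM_b$.

We shall work on $\tQ$ with the reference form $\omega=\beta+a\alpha$. Its class is $rh+(a_0+a)\eta$, which differs from that of the theorem by a rescaling and a change of parameter. Let $\mathcal H_a$ be the set of smooth $\varphi$ on $\tQ$ for which $\omega_\varphi$ is the pull-back of a K\"ahler form on $Q$. For $\varphi\in\mathcal H_a$ put
\[
\mu=\MA(\varphi),\qquad\nu=p_*\mu .
\]
Define functions on $B$ by
\[
e(\varphi)=\frac1{(N+1)V_F}\sum_{j=0}^Np_*\big(\varphi\,\beta^j\wedge\beta_\varphi^{N-j}\big),\qquad
m(\varphi)=\frac{p_*(\varphi\beta^N)}{V_F},
\]
and let $\varphi^+$ be the maximum of $\varphi$ on each fibre. Thus $e=e(\varphi)$ is the functional $\bE$ of the fibres, and $m=m(\varphi)$ is the fibrewise mean. Both are smooth and $\mathfrak S_d$-invariant.

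In what follows, constants $C$ are independent of $a$ and $\varphi$. We have
\begin{equation}\label{order}
e\le m\le\varphi^+\le m+C .
\end{equation}
For the last inequality, dominate $\beta$ by a K\"ahler form on $\tQ$, and use the uniform lower bound for the Green functions of the fibres of the submersion $p$. Also
\begin{equation}\label{ddce}
dd^ce(\varphi)=\frac{p_*\beta_\varphi^{N+1}}{(N+1)V_F}-\beta_1 .
\end{equation}
Since $\beta_\varphi=\omega_\varphi-a\alpha$, this gives $dd^ce\ge-a\alpha-\beta_1$. Similarly, $dd^cm\ge-a\alpha-(N+1)\beta_1$. There is thus a constant $C_0>0$ such that
\begin{equation}\label{primes}
e':=\frac e{a+C_0}\in\mathcal P,\qquad m':=\frac m{a+C_0}\in\mathcal P .
\end{equation}

By \eqref{ident} and \eqref{ric}, the K-energy of $Q$, with a suitable additive normalization, is
\begin{equation}\label{split}
\bM(\varphi)=\Big[\Ent(\mu|\Omega)+\int(\varphi-e)\,d\mu\Big]
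+\Big[\bJ_{a\alpha+\xi}(\varphi)-\bE(\varphi)+\int e\,d\nu\Big].
\end{equation}
We denote the two brackets by $\bM^{\rm f}$ and $\bM^{\rm b}$, and estimate them in turn.

\subsection{The estimate along the fibres}

Let $\omega_F\in c_1(F)$ be the product Fubini--Study form, and put $\Omega_F=\omega_F^N/V_F$. Using \eqref{triv}, define $\kappa$ on $B^\circ\times F$ by
\[
f^*\Omega=e^\kappa\,\Omega_B\wedge\Omega_F .
\]

\begin{lemma}\label{kappa}
We have $|\kappa|\le C(1+\ell)$ and $e(\kappa)=b\ell+O(1)$. On each fibre over $B^\circ$, the form $\beta_\kappa$ restricts to $\omega_F$.
\end{lemma}

\begin{proof}
Take a common resolution of $\tQ$ and $B\times F$ that is an isomorphism over $B^\circ$. On it, each of the two volume forms is a positive volume form times the squared modulus of a holomorphic Jacobian that vanishes only over $D$. This gives the bound on $\kappa$.

By \eqref{ric}, $\beta_\kappa=\omega_F+\xi+\Ric\Omega_B$, which proves the last assertion. Formula \eqref{ddce}, which is local on $B$, now gives $dd^ce(\kappa)=\sigma+\Ric\Omega_B$ on $B^\circ$. The right side is smooth on $B$ and represents $b[D]$.

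Since $e(\kappa)$ has logarithmic growth, $e(\kappa)-C\ell$ extends to a quasi-psh function on $B$ for large $C$. By the support theorem for closed currents and $\mathfrak S_d$-invariance, there is a constant $c$ such that
\[
dd^ce(\kappa)=\sigma+\Ric\Omega_B-c\,\delta_D
\]
as currents on $B$, where $\delta_D$ is the current of integration. Taking classes gives $c=b$. By the Poincar\'e--Lelong formula, $e(\kappa)-b\ell$ is smooth.
\end{proof}

\begin{proposition}\label{fibre}
For all small $\varepsilon>0$ and all ${\rm U}(r)$-invariant $\varphi\in\mathcal H_a$,
\begin{multline*}
\bM^{\rm f}\ge\Ent(\nu|\Omega_B)-(b+C\varepsilon)\int\ell\,d\nu\\
+\varepsilon\int(m-e)\,d\nu+\varepsilon\int(\varphi^+-\varphi)\,d\mu-C,
\end{multline*}
where $C$ is also independent of $\varepsilon$.
\end{proposition}

\begin{proof}
Disintegrate $\mu$ into probability measures $\mu_x$ on $F$, for $x\in B^\circ$. These are smooth, positive and invariant. The function $\psi=(\varphi-\kappa)|_{\{x\}\times F}$ is an invariant K\"ahler potential for $\omega_F$, and $e(\varphi)=e(\kappa)+\bE_F(\psi)$. The chain rule for entropy gives
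\begin{equation}\label{chain}
\bM^{\rm f}=\Ent(\nu|\Omega_B)+\int\big(e(\kappa)+\mathbf D_x(\psi)\big)\,d\nu,
\end{equation}
where $\mathbf D_x(\psi)=\Ent(\mu_x|\Omega_F)+\int\psi\,d\mu_x-\bE_F(\psi)$.

The diagonal subgroup ${\rm PU}(r)\subset{\rm PU}(r)^d$ has trivial centralizer. The Moser--Trudinger inequality of \cite[Theorem 2]{PSSW} holds on a K\"ahler--Einstein Fano manifold for potentials invariant under a closed subgroup with finite centralizer in the connected group of holomorphic isometries. In our situation it states that, for some $c>0$,
\[
-\log\int e^{-\psi}\Omega_F-\bE_F(\psi)\ge c\,(\sup\psi-\bE_F(\psi))-C .
\]
By \eqref{jensen}, $\mathbf D_x(\psi)$ is at least the left side.

By Yau's theorem, there is an invariant potential $\psi'$ with $\MA(\psi')=\mu_x$. Concavity of $\bE_F$ gives $\bE_F(\psi)-\int\psi\,d\mu_x\le\bJ_{\omega_F}(\psi')$. Hence, for some $c'>0$,
\[
\mathbf D_x(\psi)\ge\mathbf D_x(\psi')\ge c'\bJ_{\omega_F}(\psi')-C\ge c'\Big(\bE_F(\psi)-\int\psi\,d\mu_x\Big)-C .
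\]
Combining the two bounds, we obtain for all small $\varepsilon$
\[
\mathbf D_x(\psi)\ge\varepsilon\big(\sup\psi-\bE_F(\psi)\big)+\varepsilon\int(\sup\psi-\psi)\,d\mu_x-C .
\]
The two quantities multiplied by $\varepsilon$ differ from $\varphi^+-e$ and $\int(\varphi^+-\varphi)\,d\mu_x$ by at most $2\sup_F|\kappa|$. Now use \eqref{order}, \eqref{chain} and Lemma~\ref{kappa}.
\end{proof}

\subsection{The estimate along the base}

For $v\in\mathcal P$ put $\nu_v=\sum_{j=0}^d\alpha_v^j\wedge\alpha^{d-j}$. In the next lemma, $\bJ_{\xi-\beta}$ and $c_{\xi-\beta}$ refer to $(\tQ,\omega)$, while $\bJ_\sigma$ and $c_\sigma$ refer to $(B,\alpha)$.

\begin{lemma}\label{expand}
As $a\to\infty$, we have $c_{\xi-\beta}=-N+c_\sigma/a+O(a^{-2})$. For large $a$ and all $v\in\mathcal P_\infty$,
\[
|\bJ_{\xi-\beta}(av)-\bJ_\sigma(v)|\le\frac Ca\int|v|\,d\nu_v .
\]
\end{lemma}

\begin{proof}
Write $\varpi=\beta+a\alpha_v$ and $V_0=\binom ndV_F$. The binomial theorem gives
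\begin{align*}
p_*\varpi^n&=V_0a^d\big(\alpha_v^d+O(a^{-1})\big),\\
p_*\big(n\xi\wedge\varpi^{n-1}\big)&=V_0a^{d-1}\big(d\cdot\xi\wedge\alpha_v^{d-1}+O(a^{-1})\big),\\
p_*\big(n\beta\wedge\varpi^{n-1}-N\varpi^n\big)&=V_0a^{d-1}\big(d\cdot\beta_1\wedge\alpha_v^{d-1}+O(a^{-1})\big).
\end{align*}
Here $O(a^{-1})$ denotes a sum $\sum_j\alpha_v^j\wedge T_j$, where the $T_j$ are smooth forms of size $O(a^{-1})$ that do not depend on $v$. Subtracting the last line from the second and integrating gives the first assertion.

It follows that the differentials of $v\mapsto\bJ_{\xi-\beta}(av)$ and of $\bJ_\sigma$ differ by a term $O(a^{-1})$ of the same kind. These identities hold for any smooth $v$, and we integrate them along the segment from $0$ to $v$.
\end{proof}

\begin{proposition}\label{horiz}
For large $a$, all $\varphi\in\mathcal H_a$ and all $v\in\mathcal P$,
\begin{multline*}
\bM^{\rm b}\ge\bJ_\sigma(v)+\int(e-av)\,(\nu-\MA(v))\\
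-\frac Ca\int\big(|e-av|+|m-av|+|v|+1\big)\,d\nu_v .
\end{multline*}
\end{proposition}

\begin{proof}
By uniform approximation we may assume $v\in\mathcal P_\infty$, so that $av\in\mathcal H_a$. Put $\chi=a\alpha_v+\xi\ge0$ and
\[
\mathbf G(\varphi)=\bJ_{a\alpha+\xi}(\varphi)-\bE(\varphi)+a\int v\MA(\varphi).
\]
By \eqref{ident}, $\mathbf G$ differs from $\bJ_\chi-\bE$ by a constant, and $\mathbf G(av)=\bJ_{\xi-\beta}(av)$. In particular, $\mathbf G$ is convex along the geodesic $\varphi_t$ of $Q$ from $\varphi_0=av$ to $\varphi_1=\varphi$. Therefore
\begin{equation}\label{tangent}
\mathbf G(\varphi)\ge\bJ_{\xi-\beta}(av)-\int\dot\varphi_0\,d\rho ,
\end{equation}
where $-\rho$ is the differential of $\mathbf G$ at $av$. By \eqref{var}, $\rho=\sum_{j=0}^d\rho_j$ with
\[
\rho_j=\frac{a^j}V\binom nj\,\alpha_v^j\wedge\big((c_\chi+1-j)\beta^{n-j}-(n-j)\,\xi\wedge\beta^{n-j-1}\big).
\]
Here $V=d!\,V_0a^d(1+O(a^{-1}))$ and $c_\chi=d+O(a^{-1})$.

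We claim that $\rho_j\ge0$ for large $a$. It suffices to check this over $B^\circ$. At each point, $\alpha_v^j$ is a nonnegative combination of forms $\bigwedge_{k=1}^j\sqrt{-1}\,\lambda_k\wedge\bar\lambda_k$, with independent covectors $\lambda_k$ pulled back from $B$. On their common kernel, $\xi$ has rank at most $d-j$. By \eqref{xibeta}, its trace there with respect to $\beta$ is at most $d-j+\frac12$. The claim therefore holds as soon as $c_\chi\ge d-\frac12$.

For $j<d$, the smoothness of $p_*\beta^{n-j}$ gives $p_*\rho_j\le(C/a)\,\nu_v$. Convexity of $\varphi_t$ and \eqref{order} give $\dot\varphi_0\le\varphi-av\le m-av+C$. Hence
\[
\int\dot\varphi_0\,d\rho_j\le\frac Ca\int(|m-av|+1)\,d\nu_v\qquad(j<d).
\]

For $j=d$ we have $\rho_d=t_a\MA(v)\wedge\beta^N/V_F$, with a constant $t_a=1+O(a^{-1})$. At each point of $B^\circ$ the function $t\mapsto e(\varphi_t)$ is convex, so $p_*(\dot\varphi_0\beta^N)/V_F\le e-av$. Consequently
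\[
\int\dot\varphi_0\,d\rho_d\le\int(e-av)\MA(v)+\frac Ca\int|e-av|\,d\nu_v .
\]
Insert these bounds and Lemma~\ref{expand} in \eqref{tangent}. Since $\bM^{\rm b}=\mathbf G(\varphi)+\int(e-av)\,d\nu$, the proposition follows.
\end{proof}

\subsection{Existence below the threshold}

Let $\varphi\in\mathcal H_a$ be invariant, and normalize it by $\sup m=0$. Then $e'\le m'\le0$. The measure $\nu$ is $\mathfrak S_d$-invariant and has bounded density. By Ko{\l}odziej's theorem \cite{K} and uniqueness, there is $u\in\mathcal P$ with $\MA(u)=\nu$ and $\sup u=0$. Put
\[
\Lambda=1+|\bE(u)|+|\bE(e')|,\qquad \Gamma=\bI(u,e')+\int(m'-e')\,d\nu .
\]
Call a quantity \emph{negligible} if, for every $\epsilon>0$, its absolute value is at most $\epsilon\Lambda+C_\epsilon(\Gamma+1)$, with $C_\epsilon$ independent of $a$ and $\varphi$. If $R\ge0$ is negligible and $0<\gamma\le1$, then $R^\gamma\Lambda^{1-\gamma}$ is negligible, by Young's inequality.

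The set $\mathcal C=\{w\in\mathcal P: w\le0,\ \bE(w)\ge-\Lambda\}$ is convex and stable under maxima. It contains $0,u,e'$ and $m'$. By a \emph{test measure} we mean $\alpha_{u_1}\wedge\dots\wedge\alpha_{u_d}/d!$ with all $u_i\in\mathcal C$. For $w\in\mathcal C$ and a test measure $\varrho$,
\begin{equation}\label{crude}
\int|w|\,d\varrho\le C\Lambda .
\end{equation}
Indeed, if $\bar w$ is the mean of $w,u_1,\dots,u_d$, the left side is at most $C\int|\bar w|\MA(\bar w)\le C(d+1)|\bE(\bar w)|$. In particular, $\bI\le C\Lambda$ on $\mathcal C\times\mathcal C$. Thus, for functions in $\mathcal C$, the left side of \eqref{holder} is negligible whenever $\bI(u_0,v_0)$ or $\max_{j\ge1}\bI(u_j,v_j)$ is.

\begin{lemma}\label{close}
The integrals $\int(m'-e')\,d\varrho$ and $\int|u-e'|\,d\varrho$ are negligible, uniformly over test measures $\varrho$.
\end{lemma}

\begin{proof}
Both $\bI(u,e')$ and $\int(m'-e')\MA(u)$ are at most $\Gamma$. By \eqref{holder}, $\int(m'-e')\MA(e')$ is negligible. This integral bounds $\bI(m',e')$ from above, so a second application of \eqref{holder} proves the first assertion.

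Since $\sup u=\sup m'=0$, both functions are bounded in $L^1(\Omega_B)$. The first assertion then shows that $\int|u-e'|\,\Omega_B$ is negligible. Put $w=\max(u,e')$. We have $|u-e'|=(w-u)+(w-e')$, and locality of the Monge--Amp\`ere operator gives
\[
\bI(w,u)+\bI(w,e')=\bI(u,e')\le\Gamma .
\]
By \eqref{holder}, we may replace $\Omega_B$ by $\varrho$ at a negligible cost.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}{\rm (i)}]
We apply Proposition~\ref{horiz} with $v=(u+e')/2$. By Lemma~\ref{close} and \eqref{var}, the quantities
\[
\bJ_\sigma(v)-\bJ_\sigma(u),\qquad \bE(e')-\bE(u),\qquad \bI(u,v)
\]
are negligible. By Lemma~\ref{close}, \eqref{primes} and \eqref{crude}, the last term in Proposition~\ref{horiz} is bounded by $C\Lambda/a$ plus a negligible quantity.

Since $e'-v=v-u$, the middle term is
\[
\int(e-av)(\nu-\MA(v))=a\,\bI(u,v)+C_0\int e'\,(\MA(u)-\MA(v)).
\]
The last integral is negligible by \eqref{holder}. Integration by parts gives
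\[
\bI(u,v)=\frac1{d!}\sum_{j=0}^{d-1}\int d(u-v)\wedge d^c(u-v)\wedge\alpha_u^j\wedge\alpha_v^{d-1-j}.
\]
As $\alpha_v\ge\alpha_{e'}/2$, it follows that $\bI(u,v)\ge2^{-d-1}\bI(u,e')$.

We now add Proposition~\ref{fibre}, with $\varepsilon\le2^{-d-1}$. By \eqref{split},
\[
\bM(\varphi)\ge\bM_b(u)-C\varepsilon\int\ell\,d\nu+\varepsilon a\Gamma+\varepsilon\int(\varphi^+-\varphi)\,d\mu-\frac{C\Lambda}a-R,
\]
where $R$ is negligible. Since $b<2/d$, Proposition~\ref{base} allows us to fix $\varepsilon$ so small that the first two terms together are at least $6\varepsilon_1|\bE(u)|-C$, for some $\varepsilon_1>0$. Moreover, $\Lambda-2|\bE(u)|$ is negligible. We bound the sum of all negligible terms by $\varepsilon_1\Lambda+C(\Gamma+1)$ and obtain
\[
\bM(\varphi)\ge\Big(2\varepsilon_1-\frac Ca\Big)\Lambda+(\varepsilon a-C)\Gamma+\varepsilon\int(\varphi^+-\varphi)\,d\mu-C .
\]
For all large $a$, therefore,
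\[
\bM(\varphi)\ge\varepsilon_1\Lambda+\varepsilon\int(\varphi^+-\varphi)\,d\mu-C .
\]
Finally, \eqref{order} and \eqref{crude} give
\[
\sup\varphi-\int\varphi\,d\mu\le C+\int(\varphi^+-\varphi)\,d\mu+C(a+C_0)\Lambda .
\]
Hence, for each large $a$, the K-energy is coercive on invariant potentials. Theorem~\ref{CC} provides the cscK metric.
\end{proof}

\subsection{Instability above the threshold}

Let $(\mathcal Y,\mathcal A)\to\PP^1$ be a normal compactified test configuration for an $n$-dimensional manifold $Y$ with K\"ahler class $L$. Up to a positive factor, its Donaldson--Futaki invariant is
\[
{\rm DF}=K_{\mathcal Y/\PP^1}\cdot\mathcal A^n-\frac{c_K}{n+1}\,\mathcal A^{n+1},\qquad c_K=\frac{nK_YL^{n-1}}{L^n}.
\]
If $L$ contains a cscK metric, then ${\rm DF}\ge0$; see \cite{Do} for rational classes and \cite{DR,SD} in general.

We destabilize the pair $(B,bD)$ by blowing up the locus where all vortices coincide, as in the work of Odaka and Sun on pairs that are not log canonical \cite{OS}. We then lift the degeneration to $Q$. Related obstructions for fibrations were obtained by Hattori \cite{Ha1,Ha2}.

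\begin{proof}[Proof of Theorem~\ref{main}{\rm (ii)}]
Let $Z\cong\Sigma$ be the small diagonal of $B$. Let $\mathcal B$ be the blow-up of $B\times\PP^1$ along $Z\times\{0\}$, with exceptional divisor $\mathcal E$. For small rational $\epsilon>0$, the class $\mathcal L=\eta-\epsilon\mathcal E$ is ample over $\PP^1$. The strict transform of $D\times\PP^1$ is $\mathcal D=D-\binom d2\mathcal E$, and
\[
K_{\mathcal B/\PP^1}+b\mathcal D=K_B+bD+(d-1)\Big(1-\frac{bd}2\Big)\mathcal E .
\]
As $\mathcal E$ is a $\PP^{d-1}$-bundle over $Z$ and $\eta\cdot Z=d$, we have
\[
\mathcal E\cdot\mathcal L^d=d^2\epsilon^{d-1}+O(\epsilon^d),\quad (K_B+bD)\cdot\mathcal L^d=O(\epsilon^d),\quad \mathcal L^{d+1}=O(\epsilon^d).
\]
Since $b>2/d$, we can fix $\epsilon$ so that
\begin{equation}\label{DFb}
{\rm DF}_b:=(K_{\mathcal B/\PP^1}+b\mathcal D)\cdot\mathcal L^d-\frac{c_\sigma}{d+1}\mathcal L^{d+1}<0 .
\end{equation}

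Put $\mathcal X=\mathcal B/\mathfrak S_d$. We identify rational divisor classes on $\mathcal X$ with their pull-backs to $\mathcal B$; in particular, $\mathcal L$ descends to $\mathcal X$. Let $U\subset\mathcal B$ be the open set on which $\mathfrak S_d$ acts freely. The group acts faithfully on both components of the central fibre, so $U$ meets both. Hence the smooth open set
\[
\mathcal X^\circ=\big(X\times(\PP^1\setminus0)\big)\cup\big(U/\mathfrak S_d\big)
\]
has complement of codimension at least two in $\mathcal X$.

By \eqref{triv}, the families $Q\times(\PP^1\setminus0)$ and $(U\times F)/\mathfrak S_d$ glue to a $\mathbb C^*$-equivariant family $\mathcal Q^\circ\to\mathcal X^\circ$. Its relative anticanonical bundle is relatively ample, by Lemma~\ref{canon}. For large $k$, extend the direct image of its $k$-th power to an equivariant coherent sheaf $\mathcal V$ on $\mathcal X$. Let $\Pi:\mathcal Q\to\mathcal X$ be the normalization of the closure of $\mathcal Q^\circ$ in $\PP(\mathcal V)$. Put
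\[
\mathcal G=\tfrac1kc_1(\mathcal O(1))-D,\qquad \mathcal A=\mathcal G+a\mathcal L,
\]
where $D$ stands for the total pull-back of $\frac12\Delta$. By Lemma~\ref{canon}, $(\mathcal Q,\mathcal A)$ is a test configuration for $(Q,rh+a\eta)$ when $a$ is large.

Weil divisor classes on $\mathcal X$ are determined on $\mathcal X^\circ$, and over this set $\mathcal G+D$ is the relative anticanonical class. The rational divisor class $\Pi_*(\mathcal G+D)^{N+1}$ vanishes on $U/\mathfrak S_d$, because the family is a product over $U$. It is therefore a multiple of the irreducible complementary divisor, hence of $\mathcal D$. Lemma~\ref{push}, applied over a general point of $\PP^1$, shows that it equals $-(N+1)V_F(b+1)\mathcal D$. Using $K_{\mathcal X}=K_{\mathcal B}-\mathcal D$, we find
\begin{align*}
\Pi_*\mathcal G^{N+1}&=-(N+1)V_F\big((b+1)\mathcal D+D\big),\\
\Pi_*\big((K_{\mathcal Q/\PP^1}+\mathcal G)\,\mathcal G^N\big)&=V_F\big(K_{\mathcal B/\PP^1}-\mathcal D-D\big).
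\end{align*}
Also, $K_{\mathcal Q/\PP^1}+\mathcal G$ is trivial on a general fibre of $\Pi$. Expanding in powers of $a$, and computing the intersection numbers on the right on $\mathcal B$, we get
\begin{align*}
K_{\mathcal Q/\PP^1}\cdot\mathcal A^n+\frac N{n+1}\mathcal A^{n+1}
&=\frac{V_0}{d!}\,a^d\,(K_{\mathcal B/\PP^1}+b\mathcal D)\cdot\mathcal L^d+O(a^{d-1}),\\
\frac{\mathcal A^{n+1}}{n+1}&=\frac{V_0}{d!}\,a^{d+1}\frac{\mathcal L^{d+1}}{d+1}+O(a^d).
\end{align*}
By Lemma~\ref{expand}, $c_K=-N+c_\sigma/a+O(a^{-2})$; the shift by $a_0$ affects only the error term. Hence
\[
{\rm DF}(\mathcal Q,\mathcal A)=\frac{V_0}{d!}\,{\rm DF}_b\;a^d+O(a^{d-1}),
\]
which is negative for all large $a$ by \eqref{DFb}.
\end{proof}

For $(r,d)=(5,63)$ we have $b=2/d$. The pair $(B,bD)$ is then log canonical but not Kawamata log terminal, and neither argument applies. We also note that the lower bound on the area in Theorem~\ref{main}, unlike that in Theorem~\ref{abelian}, is not explicit and may depend on $\Sigma$. Smaller areas, and nonabelian vortices on the sphere, are not treated here.

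\end{document}
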